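# Strong multiplication can cost an exponential factor in linear secret sharing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cramer, Damgård and Maurer (2000) showed that a linear secret sharing scheme for a $Q_2$ adversary structure can be made multiplicative at twice the size. They left open whether a scheme for a $Q_3$ structure can be made *strongly* multiplicative with polynomial overhead. We show that it cannot. We construct explicit $Q_3$ structures on $n$ players that have an ideal linear scheme, while every strongly multiplicative linear scheme for them, over any field, has size $2^{\Omega(n)}$. This is optimal up to the constant in the exponent, and it holds even after amortizing over long secrets. A superpolynomial gap persists for $Q_k$ structures, for every fixed $k$.

## 1. Introduction

### 1.1 The problem

An *adversary structure* on a set $P$ of $n$ players is a nonempty family $\mathcal A$ of subsets of $P$ that is closed under taking subsets. It is $Q_k$ if no $k$ of its members, with repetitions allowed, cover $P$.

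A *linear scheme* over a field $F$ consists of a finite-dimensional vector space of *sharings* $c$, a surjective linear map $c\mapsto s(c)\in F^\kappa$ giving the secret, and linear maps $c\mapsto c_\pi\in F^{d_\pi}$ giving the shares of the players $\pi\in P$. Its *size* is $\sum_\pi d_\pi/\kappa$. An *LSSS* is a linear scheme with $\kappa=1$. It is *ideal* if every $d_\pi=1$.

A set of players is *qualified* if its shares determine the secret. It is *private* if every secret has a sharing that vanishes on it. Over a finite field this is the usual perfect privacy. In an LSSS every set is either private or qualified. A scheme *realizes* $\mathcal A$ if the members of $\mathcal A$ are private and all other sets are qualified.

A linear scheme is *strongly multiplicative for $\mathcal A$* if all members of $\mathcal A$ are private and, for every $C\in\mathcal A$, there are bilinear forms $W^C_\pi$ such that

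$$\langle s(c),s(c')\rangle=\sum_{\pi\notin C}W_\pi^C(c_\pi,c'_\pi)\qquad\text{for all sharings }c,c'. \tag{1}$$

Here $\langle\cdot,\cdot\rangle$ is any fixed nondegenerate bilinear form on $F^\kappa$. For $\kappa=1$ this is the definition of [CDM]: the honest players alone can turn their shares into additive shares of the product. For $\kappa>1$ it covers coordinatewise products, by summing the coordinates. It also covers products in an extension field, by applying a nonzero linear functional.

Strong multiplication is the property that [CDM] use for error-free multiparty computation against an active adversary. It is achievable exactly when $\mathcal A$ is $Q_3$.

> **Problem** ([CDM], restated in [C+] and [Z+]). If a $Q_3$ structure is realized by an LSSS of size $\ell$, does it have a strongly multiplicative LSSS of size polynomial in $\ell$?

### 1.2 Previous results

For ordinary multiplication, where (1) is required only for $C=\emptyset$, size $2\ell$ suffices for every $Q_2$ structure [CDM].

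For strong multiplication, the known general constructions are exponential. For example, write $s=\sum_{A\in\mathcal A}\rho_A$ and give $\rho_A$ to every player outside $A$. This replicated scheme has size at most $n2^n$. It satisfies (1) because some player outside $A\cup B\cup C$ knows $\rho_A\rho'_B$. Efficient constructions are known for special classes, including threshold, hierarchical threshold [KNN] and multipartite structures with boundedly many parts [EKN].

Two papers proposed approaches to the problem. Cramer et al. [C+] proved that strong multiplication implies efficient error correction. Zhang et al. [Z+] proved that it is equivalent, up to quadratic overhead, to *3-multiplicativity*: the product of three secrets is a sum of local trilinear forms in the shares.

For ordinary LSSS, Pitassi and Robere [PR] proved explicit $2^{\Omega(n)}$ lower bounds over every field. Khazaei [Kh] recently extended them to vector secrets, and Nir [Ni] showed that the worst-case size over a fixed finite field is $2^{n/2\pm o(n)}$. These results concern structures that are already hard without multiplication, so they do not bound the overhead. To my knowledge, no superpolynomial lower bound on the overhead was known over any field.

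### 1.3 New results

**Theorem 1.** For infinitely many $n$ there is an explicit $Q_3$ structure $\mathcal A$ on $n$ players with the following properties.

1. Over every field, $\mathcal A$ is realized by an LSSS with at most three field elements per player. Its qualified sets are recognized by a monotone formula with at most $3n$ leaves.
2. Every linear scheme that is strongly multiplicative for $\mathcal A$, over any field and with any secret dimension, has size $2^{\Omega(n)}$.

**Theorem 2.** Fix a prime power $q$.

1. If $q\ge3$, then for infinitely many $n$ there is an explicit *ideal* LSSS over $\mathbb F_q$ on $n$ players whose adversary structure is $Q_3$ and satisfies Theorem 1(2).
2. For every $k\geq3$ there is $\varepsilon>0$ such that, for infinitely many $n$, there is an explicit ideal LSSS over $\mathbb F_q$ on $n$ players whose adversary structure is $Q_k$ and satisfies Theorem 1(2) with the bound $2^{\Omega(n^\varepsilon)}$.

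"Explicit" means that the small scheme can be constructed in time polynomial in $n$. Thus the problem has a negative answer, and the worst-case overhead is $2^{\Theta(n)}$. The results are asymptotic: the constants in the exponents are extremely small, and I have not optimized them.

### 1.4 Method and credit

Our setting resembles that of the star-product method that Makkonen and Hollanti [MH] use for secure distributed matrix multiplication. The local products of two linear sharings lie in the star product of the two codes. Decoding is a linear map on that product, and it must be correct for every choice of the randomness. A dimension count then gives a lower bound for all linear schemes at once. Star products also have a long history in secret sharing itself [CDN].

Equation (1) gives one such decoding map for each $C$. No single $C$ can yield a large gap, because deleting $C$ leaves a $Q_2$ structure, where the factor-two construction applies. We therefore combine many decoding maps into one matrix and bound its rank.

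The rank argument adapts Razborov's rank method [Ra, Gá] and the Nullstellensatz lifting of [PR], with the equality gadget of [dR+]. One step sorts terms according to whether they have few distinct rows or few distinct columns, as in [CLP]. That a three-party search problem can be hard when all its two-party versions are easy was observed in [DKW].

The main new ingredient is the way the gadgets are arranged. We make copies of each variable and distribute them over the three *pairs* of three parties. Each party's input then splits into independent blocks of constant size, which gives the small LSSS. The joint problem keeps its large Nullstellensatz degree, which gives the lower bound.

The only external result used in the proofs is the existence of explicit expanders.

## 2. Product identities

A *product identity* for $\mathcal A$ consists of a field $F$, an integer $\kappa\ge1$, and a finite list of terms. Term $i$ has an *owner* in $P$, a dimension $d_i$, and functions

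$$U_i:\mathcal A\to F^{\kappa\times d_i},\qquad W_i:\mathcal A\to F^{d_i\times d_i},\qquad V_i:\mathcal A\to F^{d_i\times\kappa}.$$

Each of these three functions must vanish at every set that contains the owner, and

$$\sum_i U_i(A)\,W_i(C)\,V_i(B)=I_\kappa\qquad\text{for all }A,B,C\in\mathcal A. \tag{2}$$

A player may own several terms. The *cost* of the identity is $\sum_i d_i/\kappa$. Let $\tau(\mathcal A)$ be the infimum of the costs, over all fields and all $\kappa$.

**Lemma 3.** Every linear scheme that is strongly multiplicative for $\mathcal A$ has size at least $\tau(\mathcal A)$.

*Proof.* Choose bases $(e_h)$ and $(e'_h)$ of $F^\kappa$ that are dual under $\langle\cdot,\cdot\rangle$. For each $A\in\mathcal A$ and each $h$, privacy gives a sharing of $e_h$ and a sharing of $e'_h$ that vanish on $A$.

We use one term for each player $\pi$. Row $h$ of $U_\pi(A)$ is the share of $\pi$ in the first sharing. Column $h$ of $V_\pi(A)$ is its share in the second. Let $W_\pi(C)$ be the matrix of $W^C_\pi$ if $\pi\notin C$, and zero otherwise. Each entry of (2) is then an instance of (1). ∎

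## 3. A constraint system that is hard over every field

Consider a set $N$ of Boolean variables and a set $\mathcal C$ of constraints, where constraint $v$ is a predicate on the variables in $N_v\subseteq N$.

A *$d$-design over $F$* is a linear functional $L$ on the functions $\{0,1\}^N\to F$ such that $L(1)=1$, and $L(\varphi\psi)=0$ whenever

- for some constraint $v$, the function $\varphi$ depends only on $N_v$ and vanishes on all assignments that satisfy $v$; and
- $\psi$ depends on at most $d$ variables.

**Lemma 4.** For infinitely many $m$ there is an explicit unsatisfiable system with $m$ variables such that:

- $1\le |N_v|\le24$ for every $v$, and each variable belongs to exactly two of the sets $N_v$;
- for some $d\ge m/300$, the system has a $d$-design over every algebraically closed field.

The proof is the standard argument for Tseitin systems [BGIP]. We combine the moduli 2 and 3 to handle every characteristic. A related device appears in [BG].

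*Proof.* For every square $r$ there is an explicit loopless multigraph on $r$ vertices, of maximum degree at most 8, in which every set $Y$ of at most $r/2$ vertices has at least $|Y|/3$ edges to its complement. One may take the Margulis–Gabber–Galil graph with its loops deleted [HLW, Section 8]. In particular, the graph is connected.

Take $r\ge5400$. Let $\mathcal C$ be the vertex set and $E$ the edge set. Orient the edges and fix a vertex $v_0$.

**The system.** Give each edge three Boolean variables. They encode a label through a fixed surjection $\{0,1\}^3\to\mathbb Z_2\sqcup\mathbb Z_3$. Constraint $v$ says that all labels at $v$ lie in the same group, and that in this group

$$\text{(sum of outgoing labels)}-\text{(sum of incoming labels)}=[v=v_0].$$

If every constraint held, connectivity would put all labels in one group. Summing over $v$ would then give $0=1$. So the system is unsatisfiable.

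We have $m=3|E|\le12r$. Put $d=\lfloor r/24\rfloor-8$, so that $d\ge r/25\ge m/300$.

**The design.** Choose $p\in\{2,3\}$ different from the characteristic of $F$, and a primitive $p$th root of unity $\zeta\in F$. The characters $\chi_f(\lambda)=\zeta^{f\cdot\lambda}$, for $f\in\mathbb Z_p^E$, form a basis of the functions $\mathbb Z_p^E\to F$.

For $g:\mathcal C\to\mathbb Z_p$, let $\partial g\in\mathbb Z_p^E$ assign $g(\text{tail})-g(\text{head})$ to each edge. Define a linear functional by

$$L_0(\chi_f)=\begin{cases}\zeta^{g(v_0)}&\text{if }f=\partial g\text{ for some }g\text{ with }|\operatorname{supp}g|<r/2,\\0&\text{otherwise.}\end{cases}$$

Two such functions $g$ differ by a constant and have a common zero, so they are equal. Hence $L_0$ is well defined, and $L_0(1)=1$.

Let $\theta_v=\chi_{\partial 1_v}-\zeta^{[v=v_0]}$, where $1_v$ is the indicator function of $v$. This function depends only on the edges at $v$, and it vanishes exactly on the labelings that satisfy constraint $v$. We claim that

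$$L_0(\chi_f\,\theta_v)=0\qquad\text{whenever }|\operatorname{supp}f|\le r/24. \tag{3}$$

If $f$ is not in the image of $\partial$, then neither is $f+\partial1_v$, and (3) follows.

Suppose that $f=\partial g$. Every edge between different level sets of $g$ lies in $\operatorname{supp}f$. By expansion, the level sets of size at most $r/2$ have total size at most $6|\operatorname{supp}f|\le r/4$. So there is a larger level set, and after subtracting a constant we may assume $|\operatorname{supp}g|\le r/4$. Both $g$ and $g+1_v$ then have support smaller than $r/2$. Hence $L_0(\chi_{f+\partial1_v})=\zeta^{[v=v_0]}L_0(\chi_f)$, which is (3).

Fix an edge-by-edge encoding $\iota:\mathbb Z_p^E\to\{0,1\}^N$ of the labels, and put $L(\varphi)=L_0(\varphi\circ\iota)$. Let $\varphi,\psi$ be as in the definition of a design. Since $\varphi\circ\iota$ vanishes wherever $\theta_v$ does, it equals $\varphi'\theta_v$ for some function $\varphi'$ of the edges at $v$. The function $\varphi'\cdot(\psi\circ\iota)$ depends on at most $d+8\le r/24$ edges, so it is a combination of characters $\chi_f$ with $f$ supported on those edges. By (3), $L(\varphi\psi)=0$. ∎

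## 4. The adversary structure

Fix a system from Lemma 4 and the constant $K=2^{5400}$. Let $O=\{(v,u):u\in N_v\}$ be the set of occurrences of variables in constraints, so that $|O|=2m$.

**Inputs and wires.** Consider three inputs

$$x\in[K]^{N\sqcup O},\qquad y\in[K]^{N\sqcup O},\qquad z\in[K]^O.$$

They determine $5m$ bits, which we call *wires*:

$$\alpha_u=[x_u\ne y_u]\quad(u\in N),\qquad \beta_o=[y_o\ne z_o],\quad\gamma_o=[x_o\ne z_o]\quad(o\in O).$$

We regard $\alpha_u$, $\beta_{(v,u)}$ and $\gamma_{(v,u)}$ as copies of the variable $u$.

**Tests.** Each occurrence $o=(v,u)$ has two tests.

- Test $(o,1)$ passes if $\alpha_u=\beta_o$.
- Test $(o,2)$ passes if $\beta_o=\gamma_o$ and the assignment $(\gamma_{(v,u')})_{u'\in N_v}$ satisfies constraint $v$.

If all tests passed, then $(\alpha_u)_{u\in N}$ would satisfy the system. So **every triple $(x,y,z)$ fails some test**.

**Blocks.** Partition the coordinates of each input into blocks as follows.

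- The input $x$ has a block $\{x_u\}$ for each variable $u$, and a block $\{x_{(v,u)}:u\in N_v\}$ for each constraint $v$.
- The input $y$ has a block $\{y_u\}\cup\{y_{(v,u)}:N_v\ni u\}$ for each variable $u$.
- The input $z$ has a block $\{z_{(v,u)}:u\in N_v\}$ for each constraint $v$.

**Each test reads exactly one block of each input.** Both tests of $o=(v,u)$ read the $y$-block of $u$ and the $z$-block of $v$. The first reads the $x$-block of $u$, and the second reads the $x$-block of $v$.

**Players.** An *ordinary player* is a tuple $(t,\sigma_1,\sigma_2,\sigma_3)$, where $t$ is a test and $\sigma_1,\sigma_2,\sigma_3$ are values of its $x$-, $y$- and $z$-blocks on which $t$ fails. There are also three *special players* $p_1,p_2,p_3$. The number of players satisfies $2m\le n\le 4mK^{51}+3$, so $n=\Theta(m)$.

Define

$$\begin{aligned}
A_1(x)&=\{p_1\}\cup\{\text{ordinary players whose }\sigma_1\text{ disagrees with }x\},\\
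A_2(y)&=\{p_2\}\cup\{\text{ordinary players whose }\sigma_2\text{ disagrees with }y\},\\
A_3(z)&=\{p_3\}\cup\{\text{ordinary players whose }\sigma_3\text{ disagrees with }z\}.
\end{aligned}$$

Let $\mathcal A$ consist of all subsets of these sets.

**Lemma 5.** The structure $\mathcal A$ is $Q_3$ and satisfies Theorem 1(1).

*Proof.* Three members of $\mathcal A$ that cover the special players must lie in sets $A_1(x)$, $A_2(y)$ and $A_3(z)$, in some order. Some test fails on $(x,y,z)$. This test, with the values of its three blocks, is a player outside all three sets. So $\mathcal A$ is $Q_3$.

To share $s$, write $s=s_1+s_2+s_3$. For each block $b$ of the $j$th input, separately write $s_j=\sum_\sigma\rho_{b,\sigma}$, where $\sigma$ ranges over the values of $b$. The sharings are all solutions of these linear equations. Player $p_j$ receives the two elements $s_{j'}$ with $j'\ne j$. An ordinary player $(t,\sigma_1,\sigma_2,\sigma_3)$, where $t$ reads blocks $b_1,b_2,b_3$, receives $\rho_{b_1,\sigma_1}$, $\rho_{b_2,\sigma_2}$ and $\rho_{b_3,\sigma_3}$.

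Given $x$, set $s_1=1$, set $\rho_{b,x|_b}=1$ for every $x$-block $b$, and set all other summands to zero. This is a sharing of 1 that vanishes on $A_1(x)$. So $A_1(x)$ is private, and likewise so are $A_2(y)$ and $A_3(z)$.

The values of different blocks can be chosen independently. Therefore a set $B$ lies in no $A_1(x)$ if and only if

$$B\text{ contains }p_2\text{ or }p_3,\quad\text{or}\quad\text{for some }x\text{-block }b,\ B\text{ holds }\rho_{b,\sigma}\text{ for every }\sigma. \tag{4}$$

In either case $B$ can compute $s_1$. The same reasoning applies to $s_2$ and $s_3$, so every set outside $\mathcal A$ is qualified.

Finally, (4) is a monotone formula in which each player appears at most once. The conjunction of the three such formulas recognizes the qualified sets. ∎

## 5. The lower bound

**Proposition 6.** The structure of Section 4 satisfies $\tau(\mathcal A)\ge2^m$.

*Proof.* Take any product identity for $\mathcal A$. It remains valid over the algebraic closure of its field, so we may assume that $F$ is algebraically closed. Let $L$ be the $d$-design from Lemma 4.

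Let $\mathcal W$ be the set of wires. For a wire $\omega$, let $u(\omega)$ be the variable of which it is a copy. Let $\delta_\omega(x,y,z)\in\{0,1\}\subseteq F$ indicate that the two coordinates compared by $\omega$ are *equal*. For a bit $b$,

$$\delta_\omega-b\ne0\quad\Longleftrightarrow\quad\text{the wire }\omega\text{ has value }b. \tag{5}$$

For $S\subseteq\mathcal W$, put $\Delta_S=\prod_{\omega\notin S}\delta_\omega$. Define

$$T(x,y,z)=L\Big(a\mapsto\prod_{\omega\in\mathcal W}\big(\delta_\omega(x,y,z)-a_{u(\omega)}\big)\Big),\qquad M(x,y)=\sum_zT(x,y,z).$$

Thus $M$ is a $K^{3m}\times K^{3m}$ matrix.

**Step 1: $\operatorname{rank}M\ge(K-1)^{3m}$.**

Expanding the product gives $T=\sum_S\mu_S\Delta_S$ with constants $\mu_S\in F$, where $\mu_\emptyset=L(1)=1$.

Let $I$ and $J$ be the $K\times K$ identity and all-ones matrices. The matrix $\sum_z\Delta_S(\cdot,\cdot,z)$ is a Kronecker product with one factor for each element of $N\sqcup O$.

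- The factor of $u\in N$ is $I$ if $\alpha_u\notin S$, and $J$ otherwise.
- The factor of $o\in O$ is $I$, $J$ or $KJ$, according to whether $S$ contains zero, one or two of $\beta_o,\gamma_o$.

For $S=\emptyset$ this product is the identity. For $S\neq\emptyset$, some factor is a multiple of $J$. Hence $M$ acts as the identity on $(\ker J)^{\otimes3m}$. This space has dimension $(K-1)^{3m}$ in every characteristic.

**Step 2: on the box of a player, only large sets $S$ are needed.**

The *box* of an ordinary player $\pi=(t,\sigma_1,\sigma_2,\sigma_3)$ is the set of triples $(x,y,z)$ that agree with $\sigma_1,\sigma_2,\sigma_3$. We claim that there are constants $\mu_{\pi,S}$ such that

$$T=\sum_{|S|>d}\mu_{\pi,S}\,\Delta_S\qquad\text{on the box of }\pi. \tag{6}$$

Let $t$ be a test of the occurrence $o=(v,u)$, and let $\mathcal W_t$ be the set of wires that it mentions. These wires are constant on the box. Therefore

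$$\varphi(a)=\prod_{\omega\in\mathcal W_t}(\delta_\omega-a_{u(\omega)})$$

is the same function of $a$ throughout the box. It depends only on the variables in $N_v$.

Suppose that $\varphi(a)\ne0$. By (5), each wire $\omega\in\mathcal W_t$ has value $a_{u(\omega)}$. If $a$ also satisfied constraint $v$, then $t$ would pass, whichever of the two tests it is. But $t$ fails on the box. So $\varphi$ vanishes on every assignment that satisfies $v$.

Expanding the remaining factors gives, on the box,

$$T=\sum_{S\subseteq\mathcal W\setminus\mathcal W_t}(-1)^{|S|}\,L\Big(\varphi\cdot\prod_{\omega\in S}a_{u(\omega)}\Big)\,\Delta_{S\cup\mathcal W_t}.$$

The coefficients with $|S|\le d$ vanish because $L$ is a $d$-design. This proves (6).

**Step 3: large sets $S$ give small rank.**

Abbreviate $U_i(A_1(x))$, $V_i(A_2(y))$ and $W_i(A_3(z))$ to $U_i(x)$, $V_i(y)$ and $W_i(z)$. Let $G_{i,S}$ be the block matrix whose $(x,y)$ entry is the $d_i\times d_i$ matrix

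$$G_{i,S}(x,y)=\sum_z\Delta_S(x,y,z)\,W_i(z).$$

We claim that

$$\operatorname{rank}G_{i,S}\le d_i\,K^{3m-|S|/2}. \tag{7}$$

Let $S_x$ consist of the $\alpha$- and $\gamma$-wires in $S$, and let $S_y$ consist of the $\alpha$- and $\beta$-wires in $S$.

Each coordinate of $x$ occurs in exactly one wire, so $\Delta_S$ is independent of $|S_x|$ coordinates of $x$. Hence $G_{i,S}$ has at most $d_iK^{3m-|S_x|}$ distinct rows. In the same way, it has at most $d_iK^{3m-|S_y|}$ distinct columns. Since $S=S_x\cup S_y$, one of these two sets has size at least $|S|/2$. This proves (7).

**Step 4: comparing ranks.**

Apply (2) to $A_1(x)$, $A_2(y)$ and $A_3(z)$, multiply by $T(x,y,z)$, and sum over $z$. This gives

$$M\otimes I_\kappa=\sum_iM_i,\qquad\text{where}\quad M_i(x,y)=\sum_zT(x,y,z)\,U_i(x)W_i(z)V_i(y).$$

If term $i$ has a special owner, then one of $U_i(x)$, $V_i(y)$, $W_i(z)$ is identically zero, so $M_i=0$.

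If term $i$ has an ordinary owner $\pi$, then $U_i(x)W_i(z)V_i(y)$ vanishes outside the box of $\pi$. We may therefore substitute (6) for $T$, and obtain

$$M_i=\operatorname{diag}_x\big(U_i(x)\big)\cdot\Big(\sum_{|S|>d}\mu_{\pi,S}\,G_{i,S}\Big)\cdot\operatorname{diag}_y\big(V_i(y)\big).$$

There are at most $2^{5m}$ sets $S$, so (7) gives $\operatorname{rank}M_i\le d_i\,2^{5m}K^{3m-d/2}$. Together with Step 1, this yields

$$\kappa\,(K-1)^{3m}\le 2^{5m}K^{3m-d/2}\sum_id_i.$$

Finally, use $K-1\ge K/2$, $d\ge m/300$ and $K=2^{5400}$:

$$\frac1\kappa\sum_i d_i\ \ge\ 2^{-8m}K^{d/2}\ \ge\ 2^{-8m}\,2^{9m}=2^m.\qquad∎$$

Since $n=\Theta(m)$, Lemma 3, Lemma 5 and Proposition 6 prove **Theorem 1**.

## 6. Ideal schemes and $Q_k$ structures

### 6.1 Making the scheme ideal

**Lemma 7.** Let $k\ge3$. Let $\mathcal A$ be a structure on $n$ players that is realized by an LSSS over $\mathbb F_q$ with at most $b$ elements per player. Assume either that

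- (i) $\mathcal A$ is $Q_k$ and $q\ge k$, or that
- (ii) $\mathcal A$ is $Q_{q^{k-1}}$.

Then there is an ideal LSSS over $\mathbb F_q$, on at most $q^bn$ players, whose adversary structure $\mathcal A^\circ$ is $Q_k$ and satisfies $\tau(\mathcal A^\circ)\ge\tau(\mathcal A)$.

*Proof.* Replace each player $\pi$ by players $(\pi,\lambda)$, one for each nonzero linear functional $\lambda$ on $\mathbb F_q^{d_\pi}$. Give $(\pi,\lambda)$ the share $\lambda(c_\pi)$. Let $\mathcal A^\circ$ be the family of private sets of this ideal scheme.

For $A\in\mathcal A$, the set $A^\circ=\{(\pi,\lambda):\pi\in A\}$ is private. Restrict a product identity for $\mathcal A^\circ$ to these sets, and reassign the terms of $(\pi,\lambda)$ to $\pi$. The result is a product identity for $\mathcal A$ of the same cost.

To prove $Q_k$, take $k$ private sets, and sharings $c^1,\dots,c^k$ of 1 that vanish on them respectively. We need a player $(\pi,\lambda)$ with $\lambda(c^j_\pi)\ne0$ for all $j$. Note that for any sharing $c$ of 1, the set $\{\pi:c_\pi=0\}$ is private in the original scheme and so belongs to $\mathcal A$.

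In case (i), some $\pi$ has $c_\pi^j\ne0$ for all $j$. The functionals that annihilate at least one of these vectors form a union of $k$ hyperplanes. This union has at most $k(q^{d_\pi-1}-1)+1<q^{d_\pi}$ elements, so a suitable $\lambda$ exists.

In case (ii), the affine span of $c^1,\dots,c^k$ consists of at most $q^{k-1}$ sharings of 1. So there is a player $\pi$ at which none of them vanishes. The affine span of $c^1_\pi,\dots,c^k_\pi$ therefore misses 0, and some linear functional equals 1 on all of it. ∎

Theorem 1 and case (i), with $k=b=3$, prove **Theorem 2(1)**.

### 6.2 From $Q_3$ to $Q_k$

**Lemma 8.** Let $k\ge3$. Let $\mathcal A$ be a $Q_3$ structure on $n$ players that is realized by an LSSS with at most three elements per player. Then there is a $Q_k$ structure $\mathcal A'$ on $n^{\binom k3}$ players with $\tau(\mathcal A')\ge\tau(\mathcal A)/k^3$. It is realized over the same field by an LSSS with at most $k\cdot3^{\binom{k-1}2}$ elements per player.

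*Proof.* **Construction.** Define structures $\mathcal A^{(j)}$ on $P^j$ recursively. On the one-point set $P^0$, let $\mathcal A^{(0)}=\{\emptyset\}$. For $D\subseteq P^j$, let $D_\pi\subseteq P^{j-1}$ be its fiber over the first coordinate $\pi$. Declare

$$D\in\mathcal A^{(j)}\quad\Longleftrightarrow\quad\{\pi:D_\pi\notin\mathcal A^{(j-1)}\}\in\mathcal A.$$

This structure is realized with at most $3^j$ elements per player. Share the secret by the scheme for $\mathcal A$, and reshare each element of the share of $\pi$ among $\{\pi\}\times P^{j-1}$ by the scheme for $\mathcal A^{(j-1)}$. A set outside $\mathcal A^{(j)}$ recovers the shares of a qualified set. For a set in $\mathcal A^{(j)}$, choose a first sharing that vanishes at the players with qualified fibers, and then resharings that vanish on all the fibers.

Let $\mathcal T$ be the set of 3-element subsets of $[k]$, in a fixed order. The new players are the tuples $t\in P^{\mathcal T}$. Put $j=\binom{k-1}2$. For $a\in[k]$, let $\mathrm{pr}_a:P^{\mathcal T}\to P^j$ keep, in order, the coordinates $R\in\mathcal T$ that contain $a$. Define

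$$\mathcal A'=\{B:\ \mathrm{pr}_a(B)\in\mathcal A^{(j)}\text{ for every }a\in[k]\}.$$

To realize $\mathcal A'$, make $k$ separate sharings of the secret by the scheme for $\mathcal A^{(j)}$. Give $t$ the share of $\mathrm{pr}_a(t)$ in the $a$th sharing, for each $a$.

**The $Q_k$ property.** Let $B_1,\dots,B_k\in\mathcal A'$. We choose the coordinates of a tuple $t$ in order and maintain the following invariant. For each $a$, the fiber of $\mathrm{pr}_a(B_a)$ over the coordinates chosen so far lies in $\mathcal A^{(j')}$, where $j'$ is the number of its remaining coordinates.

Consider the coordinate $R=\{a,b,c\}$. The values that would break the invariant for $a$ form a member of $\mathcal A$, and the same holds for $b$ and $c$. No other index is affected. Since $\mathcal A$ is $Q_3$, some value preserves the invariant. At the end every fiber is empty, so $t$ lies in none of the sets $B_a$.

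**The cost.** For $A\in\mathcal A$, put

$$\hat A=\{t:\ \text{for every }a\in[k]\text{ there is }R\ni a\text{ with }t_R\in A\}.$$

By induction on $j$, the set of tuples in $P^j$ with some coordinate in $A$ belongs to $\mathcal A^{(j)}$. Hence $\hat A\in\mathcal A'$. For $t\notin\hat A$, let $w(t,A)$ be the least $a$ such that $t_R\notin A$ for all $R\ni a$. For $t\in\hat A$, put $w(t,A)=0$.

Take a product identity for $\mathcal A'$. Replace each term $(U,W,V)$ with owner $t$ by the $k^3$ terms

$$[w(t,A)=a]\,U(\hat A),\qquad[w(t,C)=c]\,W(\hat C),\qquad[w(t,B)=b]\,V(\hat B),$$

indexed by $(a,b,c)\in[k]^3$. Their products sum to $U(\hat A)W(\hat C)V(\hat B)$, because $U,W,V$ vanish on sets that contain $t$. So (2) holds for $\mathcal A$.

Give the term $(a,b,c)$ the owner $t_R$, for any $R\in\mathcal T$ that contains $a$, $b$ and $c$. If $t_R\in A$, then $w(t,A)\notin R$. Thus all three functions vanish on sets that contain the owner, as required. The cost has been multiplied by $k^3$. ∎

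Apply Lemma 8 to the structure of Theorem 1, with $k'=q^{k-1}$ in place of $k$. Then apply Lemma 7(ii) and Lemma 3. This proves **Theorem 2(2)**, with $\varepsilon=1/\binom{k'}3$.

## 7. Further consequences

In this section $\mathcal A$ is the structure of Theorem 1.

**Corollary 9.** Every 3-multiplicative LSSS in which all members of $\mathcal A$ are private has size $2^{\Omega(n)}$.

*Proof.* As in [Z+], fix the third sharing to be a sharing of 1 that vanishes on $C$. This gives (1). ∎

Formulas of 2-out-of-4 threshold gates underlie the player-emulation approach to actively secure computation; see [KP] and the references there. They can be exponentially larger than monotone AND/OR formulas.

**Corollary 10.** Every formula built from variables and 2-out-of-4 gates that rejects all members of $\mathcal A$ has $2^{\Omega(n)}$ leaves.

*Proof.* Share the secret down the formula, using at each gate Shamir's scheme of degree 1 over $\mathbb F_5$. The resulting LSSS has one share element per leaf, and rejected sets are private. A product of three polynomials of degree at most 1 is determined linearly by four values. By induction on the formula, the scheme is 3-multiplicative. Now apply Corollary 9. ∎

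The method also gives a weaker bound for nonlinear schemes. Over $\mathbb F_2$, three bits per player suffice to realize $\mathcal A$ without multiplication.

**Corollary 11.** Consider any secret sharing scheme, possibly nonlinear, with secrets in a finite field $F$ and share alphabets $\Sigma_\pi$. Suppose that it is perfectly private for $\mathcal A$, and that it satisfies (1) for the product of secrets with arbitrary functions $W_\pi^C:\Sigma_\pi^2\to F$. Then $\max_\pi\log|\Sigma_\pi|=\Omega(n)$.

*Proof.* For each $A\in\mathcal A$, privacy gives sharings $c^0$ of 0 and $c^1$ of 1 that agree on $A$. Let $U_\pi(A)=V_\pi(A)^{\mathsf T}\in F^{\Sigma_\pi}$ be the unit vector at $c^1_\pi$ minus the unit vector at $c^0_\pi$. Let $W_\pi(C)$ be the table of $W^C_\pi$, or zero if $\pi\in C$.

The left side of (2) equals $1\cdot1-1\cdot0-0\cdot1+0\cdot0=1$. Hence $\sum_\pi|\Sigma_\pi|\ge\tau(\mathcal A)=2^{\Omega(n)}$. ∎

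These results do not exclude efficient error-free protocols for $Q_3$ structures that avoid strongly multiplicative sharing. They also leave open whether the bound in Theorem 2(2) can be raised to $2^{\Omega(n)}$.
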